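\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title[Polynomial averages beyond the mean value range]{Improving estimates for discrete polynomial averages beyond the mean value range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 42A45; Secondary 11L07, 11B30}
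\keywords{improving estimate, discrete average, discrete fractional integral, incidence bound}

\begin{document}

\begin{abstract}
Let $A_N$ be the average along the first $N$ values of an integer-valued polynomial $P$ of degree $d$. Vinogradov's mean value theorem gives
\[
\|A_Nf\|_{\ell^{p'}(\Z)}\lesssim N^{-d(\frac1p-\frac1{p'})}\|f\|_{\ell^p(\Z)}
\]
for $0\le 1/p-1/p'<1/s$ with $s\sim d^2$. We prove this with $s=d^2/2+O(d\log d)$, which doubles the known range in large degree. The proof replaces mean values by an entropy argument over random primes. For quartic $P$ we obtain the conjectured region of exponents, except for a triangle with $1/64$ of its area. This proves the Stein--Wainger conjecture on discrete fractional integrals in degree four for all orders $\lambda>1/2$. For the curve $(n,P(n))$ with $P$ quartic we obtain the entire conjectured range, up to $N^\eps$.
\end{abstract}

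\maketitle

\section{Introduction}

We study the gain in summability produced by averaging along a polynomial sequence. Fix a polynomial $P$ of degree $d$ with $P(\Z)\subset\Z$, write $[N]=\{1,\dots,N\}$, and define for finitely supported $f$
\[
A_Nf(x):=\frac1N\sum_{n\in[N]}f(x+P(n)),\qquad
I_\lambda f(x):=\sum_{n\ge1}\frac{f(x+P(n))}{n^\lambda},\quad 0<\lambda<1 .
\]
The problem is to decide for which exponents one has
\begin{align}
\|A_Nf\|_{\ell^q(\Z)}&\lesssim N^{-d(\frac1p-\frac1q)}\|f\|_{\ell^p(\Z)},\label{eq:A}\\
\|I_\lambda f\|_{\ell^q(\Z)}&\lesssim\|f\|_{\ell^p(\Z)}.\label{eq:I}
\end{align}
Implied constants may depend on $P$, on the exponents and on $\eps$, but not on $N$ or on the functions and sets involved. The number $\eps>0$ is arbitrarily small and may change from line to line. For $s>1$ put
\[
\cT(s):=\big\{(p,q):\ \tfrac1q\le\tfrac1p,\ \ \tfrac{s+1}q>\tfrac{s-1}p,\ \ \tfrac{s-1}q>\tfrac{s+1}p-2\big\}.
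\]
In the coordinates $(1/p,1/q)$ this is a triangle based on the diagonal, with its apex at $q=p'$, $1/p-1/q=1/s$. The following is expected; see \cite{HKLMY,DHV} for the first part and \cite{SW1,Pierce} for the second.

\begin{conjecture}\label{conj}
Let $d\ge2$.
\begin{enumerate}
\item The inequality \eqref{eq:A} holds in $\cT(2d-1)$.
\item The inequality \eqref{eq:I} holds exactly when $1-\lambda\le d(1/p-1/q)$, $1/q<\lambda$ and $1/p>1-\lambda$.
\end{enumerate}
\end{conjecture}

The quadratic case is understood \cite{SW1,SW2,Oberlin,IW,HLY,HKLMY}. In higher degree, Han, Kova\v c, Lacey, Madrid and Yang \cite{HKLMY} proved \eqref{eq:A} in $\cT(d^2+d)$ and asked for the optimal range. They combined the Hausdorff--Young inequality with Vinogradov's mean value theorem \cite{BDG,Wooley}. For monomials, the best known mean values of Weyl sums lower $d^2+d$ to $d^2-d+O(\sqrt d)$; see \cite{BourgainV,Wooley}. Our first theorem halves the leading term.

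\begin{theorem}\label{t:main}
Let $P$ have degree $d\ge4$, and put
\[
s_d:=\frac{d(d+1)}2+2d\big(\lfloor\log_2d\rfloor+1\big).
\]
Then \eqref{eq:A} holds in $\cT(s_d)$. In particular, it holds for $q=p'$ and $2-\frac2{s_d+1}<p\le2$.
\end{theorem}

One has $s_d<d^2+d$ for $d\ge20$. In \cite{HKLMY} the estimates for $A_N$ are projected from estimates for the moment curve in $\Z^d$. Those are false outside the closure of $\cT(d^2+d-1)$, so that route cannot give Theorem~\ref{t:main} in large degree.

In small degree an elementary argument does better, and for $d=4$ it reaches both slanted sides of the conjectured triangle.

\begin{theorem}\label{t:quartic}
If $P$ is quartic, then \eqref{eq:A} holds at every point of $\cT(7)$ with $1/p-1/q<1/8$. More generally, for $d\ge4$ it holds at every point of $\cT(2^{d-1}-1)$ with $1/p-1/q<2^{1-d}$.
\end{theorem}

For comparison, Hua's lemma and the Hausdorff--Young inequality reach the height $1/p-1/q=1/16$ when $d=4$. After adding a linear coordinate we obtain a complete result, namely Conjecture~1 of Dendrinos, Hughes and Vitturi \cite{DHV} for the curve $(n,P(n))$. On $\Z^2$ let
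\[
\widetilde A_Nf(x_1,x_2):=\frac1N\sum_{n\in[N]}f(x_1+n,x_2+P(n)).
\]

\begin{theorem}\label{t:plane}
If $P$ is quartic and $1\le p\le q\le\infty$, then
\[
\|\widetilde A_Nf\|_{\ell^q(\Z^2)}\lesssim N^\eps\big(N^{-5(\frac1p-\frac1q)}+N^{-\frac1p}+N^{-\frac1{q'}}\big)\|f\|_{\ell^p(\Z^2)}.
\]
\end{theorem}

For fractional integrals we obtain the following.

\begin{corollary}\label{c:I}
Let $d\ge4$.
\begin{enumerate}
\item If $(p,q)$ is in the range of Theorem~\ref{t:main} or \ref{t:quartic}, then \eqref{eq:I} holds for $0<1-\lambda\le d(1/p-1/q)$, equality included.
\item If $d=4$, then Conjecture~\ref{conj}(2) holds for every $\lambda>1/2$.
\item Conjecture~\ref{conj}(2) holds for every $\lambda\le2/5$. If $P(t)=t^d$ and $d>(2u)^{4u}$ for a positive integer $u$, it holds for every $\lambda\le\frac{u+1}{2u+4}$. Thus each $\lambda<1/2$ is covered for all large $d$.
\end{enumerate}
\end{corollary}

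For fourth powers, Theorem~1 of Pierce \cite{Pierce} concerns $\lambda>8/9$. She observed that the unproved Hypothesis $K^*$ of Waring's problem would give $\lambda>1/2$, without the case of equality. She was also the first to apply to this problem the theorem of Salberger and Wooley \cite{SalW} that we use in part (3). Further partial results are in Kim \cite{Kim} and in \cite{DHV}. We do not prove Conjecture~\ref{conj} in full for any $d\ge4$. What remains is described in \S\ref{s:rest}.

\smallskip
An estimate for indicator functions is a lower bound for the number of vertices of a bipartite graph in terms of its degrees. Theorem~\ref{t:main} rests on two ideas.

First, graphs that are dense and \emph{balanced} satisfy a much better bound than the mean value theorem gives (Proposition~\ref{p:inc}). We use the lattices of the Linnik--Karatsuba iteration \cite[Chapter~5]{Vaughan}, but we count cosets by entropy and a spectral gap. Averaging over the primes is in the spirit of the larger sieve \cite{Gallagher} and of Tao's entropy decrement argument \cite{Tao}.

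Second, in one dimension any graph can be balanced by multiplying it by a shifted copy of its transpose. The divisor bound shows that this loses nothing. The product is then lifted to higher dimension as in \cite{HKLMY}.

The quartic results combine Weyl differencing, as in Hua's lemma, with a separate treatment of degenerate paths, as in \cite{DHV}.

\section{Relating incidences to averages and fractional integrals}

Passing from $P$ to $d!\,P$ replaces $A_N$ by a direct sum of copies of itself, and similarly for $\widetilde A_N$. So we assume that $P\in\Z[t]$. For finite $E,F\subset\Z$ let
\[
\cN(E,F):=\#\{(x,n)\in F\times[N]:x+P(n)\in E\}=N\langle A_N\one_E,\one_F\rangle .
\]
We have $\cN(E,F)=\cN(-F,-E)$, and likewise $\|A_N\|_{p\to q}=\|A_N\|_{q'\to p'}$. Trivially $\|A_N\|_{p\to p}\le1$ and $\|A_N\|_{1\to\infty}\lesssim1/N$. If $1<p<q<\infty$ and $B\ge1/N$, then
\begin{equation}\label{eq:sets}
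\cN(E,F)\le NB|E|^{1/p}|F|^{1/q'}\ \text{ for all }E,F
\quad\Longrightarrow\quad\|A_N\|_{p\to q}\lesssim N^\eps B .
\end{equation}
Indeed, let $\|f\|_p=\|g\|_{q'}=1$. The values of $f$ or $g$ below $N^{-C}$ contribute $O(1/N)$ to $\langle A_Nf,g\rangle$ when $C$ is large, by the bounds on the diagonal. The other values form $O(\log N)$ dyadic level sets. All of this applies to $\widetilde A_N$ too.

The factor $N^\eps$ is removed in a standard way, as in \cite{HLY}.

\begin{lemma}\label{l:eps}
Let $1<p\le2\le q<\infty$ and $1/p-1/q=1/s$, with $2d\le s<\infty$. Suppose that $\cN(E,F)\lesssim N^{1-d/s+\eps}|E|^{1/p}|F|^{1/q'}$. Then \eqref{eq:A} holds on the open segment from $(1/p,1/q)$ to $(1/2,1/2)$.
\end{lemma}

\begin{proof}
Write $e(\theta)=e^{2\pi i\theta}$. The multiplier of $A_N$ is $m(\theta)=N^{-1}\sum_{n\in[N]} e(\theta P(n))$. Let $\mathfrak M$ be the set of $\theta=a/r+\beta$ with $(a,r)=1$, $r\le N^{1/4}$ and $|\beta|\le N^{1/4-d}$. Weyl's inequality and the classical major arc estimates \cite[Lemma 2.4, Theorems 7.1--7.3]{Vaughan} give, for some $c>0$,
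\[
|m|\lesssim N^{-c}\ \text{ off }\mathfrak M,\qquad
|m|\lesssim r^{\eps-1/d}(1+N^d|\beta|)^{-1/d}\ \text{ on }\mathfrak M .
\]
Hence $\|m\one_{\mathfrak M}\|_{L^u}\lesssim N^{-d/u}$ for $u>2d$, and the same holds with a loss of $N^\eps$ for $u=2d$.

Let $T$ have multiplier $m\one_{\mathfrak M}$. By Hausdorff--Young, $T$ obeys \eqref{eq:A} on the open segment, and $\|T\|_{p\to q}\lesssim N^{-d/s+\eps}$. By \eqref{eq:sets}, the last bound also holds for $A_N-T$. Interpolating it with $\|A_N-T\|_{2\to2}\lesssim N^{-c}$ absorbs the $\eps$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:I}(1),(2), assuming Theorems~\ref{t:main} and \ref{t:quartic}]
For $f\ge0$ we have $I_\lambda f\lesssim\sum_{j\ge0}T_jf$, where $T_j=2^{j(1-\lambda)}A_{2^j}$. If $1-\lambda<d(1/p-1/q)$, the norms are summable.

In the case of equality we use Bourgain's summation argument \cite{BourgainM}. Put $1/q_\pm=1/q\pm\kappa$ with $\kappa$ small, so that $\|T_j\|_{p\to q_\pm}\lesssim2^{\pm jd\kappa}$. Let $\|f\|_p=1$ and $y>0$, and define $J$ by $2^{Jd}=y^{-q}$. Estimate the terms with $j\le J$ in $\ell^{q_+}$ and the others in $\ell^{q_-}$. Chebyshev's inequality gives $|\{\sum_jT_jf>y\}|\lesssim y^{-q}$. This weak type bound holds on an open piece of the line $1-\lambda=d(1/p-1/q)$, and Marcinkiewicz interpolation proves (1).

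Let $d=4$ and $\lambda>1/2$. The points with $1/p-1/q=(1-\lambda)/4$, $1/p>1-\lambda$ and $1/q<\lambda$ lie in the range of Theorem~\ref{t:quartic}, so (1) applies to them. The other admissible pairs follow from the nesting of the $\ell^p$ spaces. Necessity is recalled in \S\ref{s:ex}.
\end{proof}

\section{Quartic polynomials}

The argument works for all $d\ge4$. For finite nonempty $E\subset\Z$ put $\cE(E):=N\|A_N\one_E\|_2^2/|E|$. By Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
\cN(E,F)^2\le N\,\cE(E)\,|E||F| .
\end{equation}

\begin{lemma}\label{l:energy}
We have
\[
\cE(E)\lesssim1+N^\eps\big(|E|/N\big)^{1/2}
\qquad\text{and}\qquad
\cE(E)\lesssim N^{1+\eps}\big(|E|/N^d\big)^{2^{2-d}} .
\]
\end{lemma}

\begin{proof}
Write $\Delta_gQ(n)=Q(n+g)-Q(n)$. For $h=(h_1,\dots,h_j)$ with $0<|h_i|<N$, let $P_h=\Delta_{h_1}\cdots\Delta_{h_j}P$. Let $J_h$ be the set of $n$ such that $n+\sum_{i\in S}h_i\in[N]$ for every $S\subset[j]$. Define
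\[
e_h:=\#\{(x,n)\in E\times J_h:x+P_h(n)\in E\},\qquad
\Lambda_j:=\frac1{N^j|E|}\sum_he_h .
\]
Then $\cE(E)=1+\Lambda_1$. Let $C_h$ count the triples $(x,n,n')\in E\times J_h\times J_h$ for which $y=x+P_h(n)$ and $y'=x+P_h(n')$ both lie in $E$. By Cauchy--Schwarz, $e_h^2\le|E|C_h$, and so
\[
\Lambda_j^2\lesssim\frac1{N^j|E|}\sum_hC_h .
\]

Let $1\le j\le d-2$. We bound this sum in two ways. Putting $g=n'-n$ gives $C_h\le e_h+\sum_{0<|g|<N}e_{(h,g)}$. Therefore
\begin{equation}\label{eq:diff}
\Lambda_j\lesssim1+(N\Lambda_{j+1})^{1/2}.
\end{equation}
Alternatively, at most $de_h$ of the triples have $y=y'$. For the others, $y'-y=P_{(h,g)}(n)$ is a nonzero integer of size $O(N^d)$ divisible by $h_1\cdots h_jg$. So $(y,y')$ leaves $O(N^\eps)$ choices for $(h,g)$. Since $P_{(h,g)}$ is nonconstant, there are then $O(1)$ choices for $n$, and $x$ is determined. Thus $\sum_hC_h\lesssim\sum_he_h+N^\eps|E|^2$, and
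\begin{equation}\label{eq:div}
\Lambda_j\lesssim1+N^\eps(|E|/N^j)^{1/2}.
\end{equation}
The case $j=1$ is the first assertion.

For $|E|<N$ the first assertion implies the second, because $d\le2^{d-2}$. Otherwise let $j\le d-2$ be maximal with $|E|\ge N^j$. Using \eqref{eq:div} once and \eqref{eq:diff} $j-1$ times, we get
\[
\cE(E)\lesssim N^{1+\eps}(|E|/N^{j+2})^{2^{-j}} .
\]
If $j=d-2$ we are done. If $i=d-2-j$ is positive, then $|E|=N^{j+2-v}$ with $v>1$, and it remains to note that $v2^{-j}\ge(v+i)2^{-j-i}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:quartic}]
Let $s=2^{d-1}$, so that $s\ge2d$. Lemma~\ref{l:energy} and \eqref{eq:CS} give the hypothesis of Lemma~\ref{l:eps} at the point $(1/2+1/s,1/2)$. Duality and interpolation with the diagonal then give the interior of the trapezoid with vertices $(0,0)$, $(1/2,1/2-1/s)$, $(1/2+1/s,1/2)$, $(1,1)$. This is the stated range.
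\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:plane}]
Define $\cN$ and $\cE$ for subsets of $\Z^2$ and the curve $(n,P(n))$. Suppose that $E$ has at most $K$ points on each vertical line. In the proof of Lemma~\ref{l:energy}, the points $y,y'$ now lie on a common vertical line, because differences of the first coordinate of the curve do not depend on $n$. So there are at most $K|E|$ pairs $(y,y')$, and \eqref{eq:div} holds with $K$ in place of $|E|$. Hence $\cE(E)\lesssim N^\eps K^{1/4}$.

Split a given $E$ into $O(\log N)$ parts according to the size of its vertical sections. In each part, either all nonempty sections have size in $[K,2K)$ for some $K$, or all have size at least $K=N^4$. For such a part,
\[
\cN(E,F)^2\lesssim N^{1+\eps}K^{1/4}|E||F|,\qquad \cN(E,F)\le|E||F|/K .
\]
The first bound comes from \eqref{eq:CS}, and is trivial when $K=N^4$. The second holds because $E$ meets at most $|E|/K$ vertical lines, and a point of $F$ has at most one neighbor on each. Eliminating $K$ gives $\cN(E,F)^9\lesssim N^{4+\eps}(|E||F|)^5$. By \eqref{eq:sets}, the norm of $\widetilde A_N$ at $(5/9,4/9)$ is $O(N^{-5/9+\eps})$. Now interpolate with the trivial bounds at $(0,0)$, $(1,1)$ and $(1,0)$.
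\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:I}(3)]
Put $w=\cN(E,F)^2/(N|E||F|)$. Then $w\le N$, and $w\le\min\{\cE(E),\cE(-F)\}$ by \eqref{eq:CS}. We claim that
\begin{equation}\label{eq:w}
Nw^{u+2}\lesssim N^\eps|E||F| ,
\end{equation}
with $u=3$ for general $P$, and with the stated $u$ for $P(t)=t^d$.

If $w\le N^\eps$, this follows from $\cN(E,F)\le d|E||F|$. Otherwise Lemma~\ref{l:energy} gives $Nw^2\lesssim N^\eps\min\{|E|,|F|\}$, and it suffices to show that $w^u\lesssim N^\eps|F|$. For $u=3$ this holds because $w\le N$. For $d>(2u)^{4u}$, Salberger and Wooley \cite{SalW} proved that
\[
\int_0^1\Big|\sum_{n\in[N]}e(\theta n^d)\Big|^{2u}d\theta\lesssim N^u .
\]
By Hausdorff--Young this gives $\cE(-F)\lesssim|F|^{1/u}$, and the claim follows.

By \eqref{eq:w} and \eqref{eq:sets}, $\|A_N\|_{r\to r'}\lesssim N^{-1/r+\eps}$ for $1/r=\frac{u+3}{2u+4}$. Interpolation extends this to all smaller $r$. Now let $\lambda\le\frac{u+1}{2u+4}$, $1/p>1-\lambda$ and $1/q<\lambda$. Take $1/r=\min\{1/p,1/q'\}$. Then $\sum_j2^{j(1-\lambda)}\|A_{2^j}\|_{r\to r'}$ converges, which proves \eqref{eq:I}.
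\end{proof}

\section{Reduction to complete exponential sums}

In this section $p$ and $q$ denote moduli. For $k\ge2$ put
\[
D_k:=k(k+1)/2,\qquad b_k:=\lfloor\log_2k\rfloor+1,\qquad s_k:=D_k+2kb_k .
\]

\begin{proposition}\label{p:inc}
Fix $2\le k\le d$, $0<\rho<2/(k+1)$, $C_0\ge1$ and $\eps>0$, and let $N$ be large in terms of these. Let $\Gamma=(\Gamma_1,\dots,\Gamma_k)$ consist of integer polynomials of degree at most $d$, with coefficients bounded by $N^{C_0}$ and with linearly independent derivatives.

Let $\mathcal G$ be a finite nonempty set of triples $(x,n,y)\in\Z^k\times[N]\times\Z^k$ with $y=x+\Gamma(n)$. Suppose that every $x$ that occurs, and every $y$ that occurs, belongs to at least $N^{1-\rho}$ triples. Then the set $X$ of all $x$ that occur satisfies
\[
|X|\ge N^{D_k-\rho s_k-\eps}.
\]
\end{proposition}

We call $n$ the \emph{label} of the triple. The plan is to fix the label modulo one small prime $p$ after another, and to show that each prime spreads $X$ over almost $p^{D_k}$ new cosets.

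Fix a small $\eta>0$ such that $1/\eta$ is an integer multiple of $k!$, and put $M=N^\eta$. Implied constants in this section may depend on $d,\rho,C_0,\eta$.

\subsection*{Lattices and their characters}
For $1\le a\le k$ let
\[
W_a(t,u):=\det\big(\Gamma'(t),\dots,\Gamma^{(a)}(t),\Gamma'(u),\dots,\Gamma^{(k-a)}(u)\big).
\]
These polynomials are nonzero. Indeed, $W_k$ is a Wronskian of independent polynomials. For $a<k$, fix a rational $t$ where $W_k$ does not vanish, and project $\mathbb Q^k$ along the span of $\Gamma'(t),\dots,\Gamma^{(a)}(t)$. The $k-a$ components of the projection of $\Gamma'$ are independent, and $W_a(t,\cdot)$ is a nonzero multiple of their Wronskian.

Let $\cP$ be the set of primes in $(M/2,M]$ modulo which no $W_a$ is the zero polynomial. The coefficients of $W_a$ are $N^{O(1)}$, so only $O(1)$ primes are excluded, and $|\cP|\asymp M/\log M$. For $p\in\cP$, call $\xi\in\{0,\dots,p-1\}$ \emph{regular} if no $W_a(\xi,\cdot)$ is the zero polynomial modulo $p$. All but $O(1)$ values of $\xi$ are regular. For regular $\xi$, let $\cB_\xi$ be the union of the $O(1)$ classes modulo $p$ on which some $W_a(\xi,\cdot)$ vanishes.

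For any $\xi$, let $L_\xi=L_\xi(p)$ be the lattice generated by $p^k\Z^k$ and the vectors $p^j\Gamma^{(j)}(\xi)/j!$, $1\le j\le k$. It has index $p^{D_k}$ when $\xi$ is regular. By Taylor's formula,
\begin{equation}\label{eq:taylor}
n\equiv\xi\pmod p\quad\Longrightarrow\quad\Gamma(n)-\Gamma(\xi)\in L_\xi .
\end{equation}
Put $\sigma_1=1/2$ and $\sigma_j=\max\{1,j/(k-j+1)\}$ for $2\le j\le k$. This sequence is nondecreasing.

\begin{lemma}\label{l:sums}
Let $\xi$ be regular, and let $\chi$ be a character of $\Z^k/L_\xi$ of order $p^j$, where $1\le j\le k$. Then
\[
\Big|p^{-j}\sum_{r\bmod p^j,\ r\notin\cB_\xi}\chi(\Gamma(r))\Big|\lesssim p^{-\sigma_j}.
\]
\end{lemma}

\begin{proof}
Write $\chi(x)=e(v\cdot x/p^j)$ with $v\not\equiv0\pmod p$, and put $Q=v\cdot\Gamma$. Since $\xi$ is regular, $Q'$ is nonzero modulo $p$. The case $j=1$ is therefore Weil's bound.

For $j\ge2$ we use \cite[Theorem 2.1]{CZ}, which says the following when $p$ is odd and $Q'$ is nonzero modulo $p$. The sum of $e(Q(r)/p^j)$ over the residues $r$ modulo $p^j$ with $r\equiv u\pmod p$ vanishes if $Q'(u)\not\equiv0\pmod p$. If $u$ is a root of $Q'$ modulo $p$ of multiplicity $\nu$, its modulus is at most $\nu p^{j-j/(\nu+1)}$. Trivially it is also at most $p^{j-1}$.

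There are at most $d$ roots, so it suffices to show that a root $u\notin\cB_\xi$ has $\nu\le k-j$. As $\chi$ is trivial on $L_\xi$, we have $Q^{(i)}(\xi)\equiv0\pmod p$ for $1\le i<j$. If $\nu>k-j$, then $v$ is orthogonal modulo $p$ to every column of $W_{j-1}(\xi,u)$. This contradicts $u\notin\cB_\xi$.
\end{proof}

Put $\kappa_1=0$ and $\kappa_j=j\rho$ for $j\ge2$. List in increasing order the distinct numbers among
\[
0,\qquad1,\qquad\min\{k,\lceil k/2\rceil+2^i-1\}\quad(0\le i<b_k).
\]
The last one is $k$. A pair $J<J'$ of consecutive numbers in this list is a \emph{block}. There are at most $b_k$ blocks besides $(0,1)$, and every block satisfies
\begin{equation}\label{eq:gap}
\kappa_{J'}<\sigma_{J+1}.
\end{equation}
This is clear for $J'\le\lceil k/2\rceil$, since $\rho<2/(k+1)$. Otherwise $J=\lceil k/2\rceil+2^i-1$ for some $i$, and
\[
J'\rho<1+\frac{2(2^{i+1}-1)}{k+1}\le1+\frac{2J+1-k}{k-J}=\frac{J+1}{k-J}.
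\]

\subsection*{Labels modulo random primes}
Let $m$ be the largest integer with $(m+k)\eta\le1-\rho$. Choose a tuple $(p_1,\dots,p_m)$ of distinct primes from $\cP$ uniformly at random. Fix $0\le i<m$, and write $q=p_1\cdots p_i$ and $p=p_{i+1}$.

\begin{lemma}\label{l:labels}
Let $A\subset[N]$ with $|A|\ge N^{1-\rho}$. Let $n$ be uniform in $A$ and independent of the primes, and put $A(r):=\#\{n'\in A:n'\equiv n\pmod r\}$. Let $1\le T\le M^{1/2}$. Then, outside an event of probability $O(T^{-1}\log^mN)$,
\begin{equation}\label{eq:labels}
A(qp^j)/A(q)\le T^3M^{\kappa_j}p^{-j}\qquad(1\le j\le k).
\end{equation}
\end{lemma}

\begin{proof}
The classes modulo $q$ with fewer than $|A|/(Tq)$ elements of $A$ have total probability at most $1/T$. So we may assume that $A(q)\ge|A|/(Tq)$.

A nonzero difference $n-n'$ has $O(1)$ prime factors in $\cP$. Hence
\begin{align*}
\EE\,A(qp)&\lesssim1+|A|M^{-i-1}\log^mN,\\
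\EE\big[A(qp^j)\mid n,p\big]&\lesssim1+A(p^j)M^{-i}\log^mN .
\end{align*}
Since $|A|\ge M^{i+k}$ and $q\le M^i$, Markov's inequality gives \eqref{eq:labels} for $j=1$. It also gives \eqref{eq:labels} for $j\ge2$, once we show that
\[
w_p(n):=p^jA(p^j)/|A|\le TM^{j\rho}
\]
outside an event of probability $O(1/T)$.

Regarded as a function of $n\in\Z$, the quantity $w_p(n)$ has period $p^j$ and mean $1$. Let $r=1/(j\eta)$, which is an integer. A product of these functions over $r$ distinct primes of $\cP$ has mean $1$ and period at most $M^{jr}=N$. Its sum over $[N]$ is thus at most $2N$, and its average over $A$ is at most $2N^\rho=2M^{j\rho r}$.

Let $\beta(n)$ be the proportion of primes in $\cP$ with $w_p(n)>TM^{j\rho}$. Averaging over $r$-tuples of distinct primes gives $\EE(\beta(n)-r/|\cP|)_+^r\le2T^{-r}$. By Jensen's inequality, $\EE\beta(n)\lesssim1/T$.
\end{proof}

\subsection*{Counting cosets}
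The next statement is a weighted form of the expander mixing lemma.

\begin{lemma}\label{l:mix}
Let $H$ be a subgroup of a finite abelian group $G$. Let $\mu\ge0$ be a function on $G$ of total mass at most $1$, with $|\sum_g\mu(g)\chi(g)|\le\tau$ for all characters $\chi$ that are nontrivial on $H$. Let $U,V$ be random elements of $G$, and let $\Omega$ be an event such that
\[
\PP(U=u,\ V=v,\ \Omega)\le c\,\mu(v-u)\min\{\PP(U=u),\PP(V=v)\}
\]
for all $u,v$. For $\theta>0$ let $\mathcal H$ be the set of $u$ with $\PP(U=u)>\PP(U\in u+H)/(\theta|H|)$. Then $\PP(U\in\mathcal H,\ \Omega)\le c(\tau+\theta^{1/2})$.
\end{lemma}

\begin{proof}
Let $f(u)=\one_{\mathcal H}(u)\PP(U=u)^{1/2}$ and $g(v)=\PP(V=v)^{1/2}$. Both have $\ell^2$ norm at most $1$, and the probability in question is at most $c\sum_{u,v}f(u)\mu(v-u)g(v)$. Let $f_0$ be the average of $f$ over the cosets of $H$. By Plancherel, $f-f_0$ contributes at most $\tau$ to the sum. Each coset contains at most $\theta|H|$ points of $\mathcal H$, so $\|f_0\|_2\le\theta^{1/2}$.
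\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:inc}]
Choose $(x,n,y)\in\mathcal G$ uniformly and independently of the primes. Let $\xi_l$ be the residue of $n$ modulo $p_l$, and for $0\le i\le m$ put
\[
Z_i:=\big(\xi_l,\ x+L_{\xi_l}(p_l)\big)_{l\le i}.
\]
Write $\mathbf H$ for Shannon entropy conditioned on the primes. The variable $Z_m$ is a function of $x$ and of $n$ modulo $p_1\cdots p_m$. Therefore
\begin{equation}\label{eq:chain}
\log|X|+m\log M\ge\mathbf H(Z_m)=\sum_{i<m}\mathbf H(Z_{i+1}\mid Z_i).
\end{equation}

Fix $i<m$, and define $q,p$ as above. By \eqref{eq:taylor}, $Z_i$ is a function of $(x,n\bmod q)$ and also of $(y,n\bmod q)$. Consequently, given $Z_i$ and $x$, the label $n$ is uniform among the labels at $x$ in one class modulo $q$. The same holds with $y$ in place of $x$.

Let $\Omega(T)$ be the event that \eqref{eq:labels} holds both for the set of labels at $x$ and for the set of labels at $y$. Its complement has probability $O(T^{-1}\log^mN)$. Let $\PP_z$ denote probability given the primes and the value $Z_i=z$. For every $1\le j\le k$ and every residue $r$ we then have
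\begin{equation}\label{eq:cond}
\PP_z\big(n\equiv r\bmod p^j,\ \Omega(T)\mid x\big)\le T^3M^{\kappa_j}p^{-j},
\end{equation}
and the same with $y$ in place of $x$. We use this with two values of the parameter, $T=N^\delta$ and $S=T^4$. Here $\delta>0$ is small in terms of $\eta,\rho,k$.

\emph{Step 1: a fixed lattice.} Fix a regular $\xi$ and a block $J<J'$. Apply Lemma~\ref{l:mix} under $\PP_z$ with
\[
G=\Z^k/(L_\xi+p^{J'}\Z^k),\qquad H=p^JG,\qquad\Omega=\Omega(S)\cap\{n\notin\cB_\xi\}.
\]
Here $U,V$ are the images of $x,y$, and $\mu(g)$ is $p^{-J'}$ times the number of residues $r\notin\cB_\xi$ modulo $p^{J'}$ with $\Gamma(r)=g$ in $G$. By \eqref{eq:cond} we may take $c=S^3M^{\kappa_{J'}}$. A character that is nontrivial on $H$ has order greater than $p^J$, so Lemma~\ref{l:sums} gives $\tau\lesssim p^{-\sigma_{J+1}}$. By \eqref{eq:gap}, $c\tau\le1/S$ if $\delta$ is small. With $\theta=(cS)^{-2}$ we obtain $\PP_z(U\in\mathcal H,\ \Omega)\le2/S$.

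The orders of the groups $H$, taken over all blocks, have product $p^{D_k}$. If $U\notin\mathcal H$ for every block, the inequalities defining the sets $\mathcal H$ telescope. They show that the coset of $x$ modulo $L_\xi$ has $\PP_z$-probability at most
\[
\Lambda:=p^{-D_k}M^{2kb_k\rho}S^{8(b_k+1)} .
\]
Call $x$ \emph{$\xi$-heavy} if its coset has larger probability. By \eqref{eq:cond}, $\PP_z(n\in\cB_\xi,\ \Omega(S))\lesssim S^3/p\le1/S$. Thus
\begin{equation}\label{eq:heavy}
\PP_z(x\text{ is $\xi$-heavy})\lesssim\PP_z(\Omega(S)^c)+1/S .
\end{equation}

\emph{Step 2: the lattice chosen by the label.} Let $\mathcal F$ be the event that $\Omega(T)$ holds, $\xi_{i+1}$ is regular, and $x$ is not $\xi_{i+1}$-heavy. By \eqref{eq:cond} with $j=1$, followed by \eqref{eq:heavy},
\begin{align*}
\PP_z(\Omega(T)\setminus\mathcal F)
&\le\frac{T^3}p\sum_{\xi}\PP_z(\xi\text{ is irregular, or $x$ is $\xi$-heavy})\\
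&\lesssim T^3\big(\PP_z(\Omega(S)^c)+1/S\big).
\end{align*}
Averaging over $z$ and the primes gives $\PP(\mathcal F)=1-O(T^{-1}\log^mN)=1-o(1)$.

A value $z'$ of $Z_{i+1}$ specifies $\xi_{i+1}$ and the coset of $x$. So \eqref{eq:cond} also gives $\PP_z(Z_{i+1}=z',\ \mathcal F)\le T^3\Lambda/p$ for every $z'$. Hence the entropy of $Z_{i+1}$ under $\PP_z$ is at least
\[
\PP_z(\mathcal F)\log\frac{\PP_z(\mathcal F)\,p}{T^3\Lambda}\ge\PP_z(\mathcal F)\log\frac p{T^3\Lambda}-1 .
\]
After averaging,
\[
\mathbf H(Z_{i+1}\mid Z_i)\ge(D_k+1-2kb_k\rho)\log M-\big(O_k(\delta)+o(1)\big)\log N .
\]

Insert this in \eqref{eq:chain}, and recall that $m\eta=1-\rho-O_k(\eta)$. We find
\[
\frac{\log|X|}{\log N}\ge(1-\rho)(D_k-2kb_k\rho)-O_k(\eta)-O_k(\delta/\eta)-o(1).
\]
The first term is at least $D_k-\rho s_k$. To finish, choose $\eta$ small, then $\delta$ small, and then $N$ large.
\end{proof}

\section{Projection of a product of two graphs}

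Let $d\ge4$ and $s=s_d$. We first project Proposition~\ref{p:inc} to the plane.

\begin{lemma}\label{l:plane}
Let $0<|h|<N$, and let $V,V'\subset\Z^2$ have at most $K$ points each. The number $R$ of pairs $(v,n)\in V\times[N]$ with $v+(P(n),-P(n+h))\in V'$ satisfies, uniformly in $h$,
\[
R\lesssim N^{1+\eps}K\big(KN^{1-2d}\big)^{1/s}.
\]
\end{lemma}

\begin{proof}
Assume that $R>0$ and that $N$ is large. Write $R=2^dKN^{1-\rho_0}$, so that $\rho_0>0$. Round $\rho_0$ up to a multiple $\rho$ of $\eps$. It suffices to prove
\begin{equation}\label{eq:K}
K\ge N^{2d-1-\rho s-\eps}.
\end{equation}
This is trivial for $\rho\ge2/3$, since $s\ge3d$. Only finitely many values of $\rho$ remain. Let $k\le d$ be the largest integer with $\rho<2/(k+1)$; then $k\ge2$. Put
\[
\Gamma(n)=\big(n,n^2,\dots,n^{k-2},P(n),-P(n+h)\big).
\]
The polynomials $P$ and $\Delta_hP$ have degrees $d$ and $d-1>k-2$, so the components of $\Gamma'$ are independent. The coefficients of $\Gamma$ are at most $N^{d+1}$.

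Consider the bipartite graph with steps $\Gamma(n)$, $n\in[N]$,
\[
\text{from }\ \prod_{j\le k-2}[N^j]\times V\qquad\text{to }\ \prod_{j\le k-2}[2N^j]\times V' .
\]
With $D=(k-2)(k-1)/2$, it has $RN^D$ labeled edges and at most $2^dKN^D$ vertices. Repeatedly deleting vertices of degree less than $N^{1-\rho}$ therefore leaves a nonempty graph. Proposition~\ref{p:inc} gives $KN^D\ge N^{D_k-\rho s_k-\eps}$, that is,
\[
K\ge N^{2k-1-\rho s_k-\eps}.
\]
For $k=d$ this is \eqref{eq:K}. For $k<d$ we have $\rho\ge2/(k+2)$ and $s_d-s_k\ge(d-k)(k+2)$. Hence $\rho(s_d-s_k)\ge2(d-k)$, and \eqref{eq:K} follows again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemma~\ref{l:eps} and interpolation with the diagonal, it is enough to show that $\cN=\cN(E,F)$ satisfies
\begin{equation}\label{eq:goal}
\cN^2\lesssim N^{2-2d/s+\eps}(|E||F|)^{1+1/s}.
\end{equation}

We make two reductions. Cut $F$ into pieces $F_i$ along consecutive intervals of length $N^d$, and let $E_i$ be the set of neighbors of $F_i$ in $E$. The $E_i$ have bounded overlap, so $\sum_i(|E_i||F_i|)^\kappa\lesssim(|E||F|)^\kappa$ for $\kappa\ge1/2$. We may thus assume that $E\cup F$ has diameter $O(N^d)$. Next, if $|E|<N$, then Lemma~\ref{l:energy} and \eqref{eq:CS} give $\cN^2\lesssim N^{1+\eps}|E||F|$. This implies \eqref{eq:goal} because $s\ge2d$. So assume that $|E|\ge N$.

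Write $\cN^2=\sum_{|h|<N}R_h$, where $R_h$ counts the pairs of incidences of the form $(x,n)$, $(x',n+h)$. We have $R_0\le\cN\min\{|E|,|F|\}$. If $R_0\ge\cN^2/2$, then $\cN^2\le4|E||F|$ and we are done. It remains to bound $\sum_{h\ne0}R_h$.

A pair counted by $R_h$ determines the point $v=(x,\,x'+P(n+h))\in F\times E$, and
\[
v+(P(n),-P(n+h))=(x+P(n),\,x')\in E\times F .
\]
The pair can be recovered from $(v,n)$, and this step preserves the sum of the two coordinates modulo $h$. For a class $c$ modulo $h$, let $K_{h,c}$ be the number of points of $F\times E$ whose coordinate sum lies in $c$. The corresponding subset of $E\times F$ has \emph{the same size}, whatever the ratio of $|E|$ to $|F|$. Lemma~\ref{l:plane} therefore gives
\[
\sum_{h\ne0}R_h\lesssim N^{1+(1-2d)/s+\eps}\sum_{h\ne0}\sum_{c\bmod h}K_{h,c}^{1+1/s}.
\]

Clearly $\sum_{h,c}K_{h,c}\le2N|E||F|$. The sum $\sum_{h,c}K_{h,c}^2$ counts $h$ together with two points $(x,y),(x',y')\in F\times E$ such that $h$ divides $x+y-x'-y'$. This integer is $O(N^d)$. It vanishes for at most $|E||F|^2$ pairs of points, and otherwise it has $O(N^\eps)$ divisors. As $|E|\ge N$,
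\[
\sum_{h,c}K_{h,c}^2\lesssim N|E||F|^2+N^\eps|E|^2|F|^2\lesssim N^\eps|E|^2|F|^2 .
\]
By H\"older's inequality,
\[
\sum_{h,c}K_{h,c}^{1+1/s}\lesssim N^\eps\big(N|E||F|\big)^{1-1/s}\big(|E||F|\big)^{2/s},
\]
and \eqref{eq:goal} follows.
\end{proof}

\section{Examples}\label{s:ex}

The first examples are those of \cite{HKLMY,DHV}. Testing $A_N$ on $\one_{\{0\}}$, using duality, and testing on an interval of length $CN^d$ give
\[
\|A_N\|_{p\to q}\gtrsim N^{-1/q'}+N^{-1/p}+N^{-d(1/p-1/q)} .
\]
So \eqref{eq:A} fails outside the closure of $\cT(2d-1)$, and for $d=4$ the two slanted sides in Theorem~\ref{t:quartic} are optimal. The same tests, with a box of sides $CN$ and $CN^4$ in place of the interval, show that Theorem~\ref{t:plane} is sharp up to $N^\eps$.

The conditions in Conjecture~\ref{conj}(2) are necessary. The first follows from $A_Nf\le N^{\lambda-1}I_\lambda f$ for $f\ge0$. The other two follow from testing $I_\lambda$ and its adjoint on $\one_{\{0\}}$.

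The main term $D_k$ of $s_k$ in Proposition~\ref{p:inc} cannot be lowered. Take the moment curve, the labels $n\le U$ with $U\asymp N^{1-\rho}$, and the boxes $\prod_j[U^j]$ and $\prod_j[2U^j]$. After the vertices of small degree are deleted, the hypotheses hold, while $|X|\lesssim N^{(1-\rho)D_k}$.

\section{The conjectured range}\label{s:rest}

In degree four, Conjecture~\ref{conj}(1) is left open in the triangle with vertices
\[
(1/2,\,3/8),\qquad(5/8,\,1/2),\qquad(4/7,\,3/7),
\]
which has $1/64$ of the area of $\cT(7)$. Conjecture~\ref{conj}(2) is left open for $2/5<\lambda\le1/2$.

In large degree, $s_d$ is still quadratic in $d$, whereas the conjectured value is linear. Closing this gap would have a strong arithmetic consequence. Suppose that Conjecture~\ref{conj}(1) holds for $t^d$. Then $\|A_N\|_{p\to2}\lesssim N^{-1/2+\eps}$ for $1/p=1/2+1/(2d)$. If $\mu$ is the kernel of $A_N$, H\"older's inequality gives $\|\mu^{*(u+1)}\|_2\lesssim N^{-1/2+\eps}\|\mu^{*u}\|_2^{1-1/d}$. By induction,
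\[
\int_0^1\Big|\sum_{n\in[N]}e(\theta n^d)\Big|^{2u}d\theta\lesssim N^{2u-d+d(1-1/d)^u+\eps}.
\]
For $u\ge2d\log d$ the excess in the exponent is at most $1/d+\eps$. Combined with the known minor arc bounds \cite{BourgainV}, this would give the asymptotic formula in Waring's problem with $O(d\log d)$ variables, in place of the present $d^2$ or so. The recent linear bound for $G(d)$ of Chow and Dietmann \cite{CD} restricts the variables to integers with special factorizations, and it does not give such a formula.

\begin{thebibliography}{99}

\bibitem{BourgainM} J. Bourgain, \emph{Estimations de certaines fonctions maximales}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{301} (1985), 499--502.

\bibitem{BourgainV} J. Bourgain, \emph{On the Vinogradov mean value}, Proc. Steklov Inst. Math. \textbf{296} (2017), 30--40.

\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.

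\bibitem{CD} S. Chow and R. Dietmann, \emph{A linear bound in Waring's problem}, arXiv:2611.29821.

\bibitem{CZ} T. Cochrane and Z. Zheng, \emph{Pure and mixed exponential sums}, Acta Arith. \textbf{91} (1999), 249--278.

\bibitem{DHV} S. Dendrinos, K. Hughes and M. Vitturi, \emph{Some subcritical estimates for the $\ell^p$-improving problem for discrete curves}, arXiv:2012.06247.

\bibitem{Gallagher} P. X. Gallagher, \emph{A larger sieve}, Acta Arith. \textbf{18} (1971), 77--81.

\bibitem{HKLMY} R. Han, V. Kova\v c, M. T. Lacey, J. Madrid and F. Yang, \emph{Improving estimates for discrete polynomial averages}, arXiv:1910.14630.

\bibitem{HLY} R. Han, M. T. Lacey and F. Yang, \emph{Averages along the square integers: $\ell^p$ improving and sparse inequalities}, arXiv:1907.05734.

\bibitem{IW} A. D. Ionescu and S. Wainger, \emph{$L^p$ boundedness of discrete singular Radon transforms}, J. Amer. Math. Soc. \textbf{19} (2006), 357--383.

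\bibitem{Kim} J. Kim, \emph{On discrete fractional integral operators and related Diophantine equations}, arXiv:1106.0203.

\bibitem{Oberlin} D. M. Oberlin, \emph{Two discrete fractional integrals}, Math. Res. Lett. \textbf{8} (2001), 1--6.

\bibitem{Pierce} L. B. Pierce, \emph{On discrete fractional integral operators and mean values of Weyl sums}, Bull. Lond. Math. Soc. \textbf{43} (2011), 597--612.

\bibitem{SalW} P. Salberger and T. D. Wooley, \emph{Rational points on complete intersections of higher degree, and mean values of Weyl sums}, J. Lond. Math. Soc. (2) \textbf{82} (2010), 317--342.

\bibitem{SW1} E. M. Stein and S. Wainger, \emph{Discrete analogues in harmonic analysis II: Fractional integration}, J. Anal. Math. \textbf{80} (2000), 335--355.

\bibitem{SW2} E. M. Stein and S. Wainger, \emph{Two discrete fractional integral operators revisited}, J. Anal. Math. \textbf{87} (2002), 451--479.

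\bibitem{Tao} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016), e8.

\bibitem{Vaughan} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd ed., Cambridge University Press, 1997.

\bibitem{Wooley} T. D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. Lond. Math. Soc. (3) \textbf{118} (2019), 942--1016.

\end{thebibliography}

\end{document}
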